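\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ex}[1]{[\![#1]\!]}
\begin{document}

\title{Activated secondary relaxation and glass-glass transitions:
a rigorous mean-field study}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equilibrium Langevin dynamics of spherical mixed $p$-spin glasses is
analyzed on times exponential in the number of spins. Just below a dynamic
glass-glass transition, in particular in the $3+16$ model, we prove that the
correlation function has two exponentially long plateaus, and we find their
heights. For large, widely separated interaction orders we obtain the whole
hierarchy of activation barriers, to leading order, at every temperature and
for any number of levels. In the two-step replica symmetry breaking region a
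Johari-Goldstein process exists and obeys a relation of Ngai's form, except
beyond an explicit line, where it merges with the structural relaxation.
\end{abstract}

\section*{}
Many glass formers relax in three stages: a fast one, a secondary or
Johari-Goldstein (JG) one \cite{JG}, and the structural, $\alpha$, one. A
mean-field explanation is suggested by Sompolinsky's proposal that each step of
Replica Symmetry Breaking (RSB) carries its own diverging time-scale \cite{So}.
Leuzzi \cite{Le}, building on Ref.~\cite{CL}, drew the static and dynamic
glass-glass transition (GGT) lines of the spherical $3+16$ model. He argued that
moves between states of one cluster are JG processes, that moves between clusters
are $\alpha$ processes, and that the two may be linked as in Ngai's Coupling
Model \cite{Ng}.

Later work supports this picture without proving it. Two-step RSB has been
established in the ground state \cite{AZ}. Three-step relaxation and a Ngai-type
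relation were found numerically in the $N=\infty$ equations, above the dynamic
transition \cite{CLP}. Multi-scale aging solutions have been classified under an
ultrametric Ansatz \cite{La}. Below the dynamic transition, however, a system of
$N$ spins at equilibrium leaves its state only by activation, and the $N=\infty$
equations, now derived rigorously \cite{DS}, see only the highest plateau. On
activated scales the rigorous results are bounds on spectral gaps and exit times
\cite{gap}, complemented by instanton computations \cite{inst}. Hierarchical
relaxation is understood for dynamics of the Generalized Random Energy Model
(GREM), where the tree is built in \cite{FG,NF}. To our knowledge, two separated
activated relaxations had not been proved for the Langevin dynamics of a $p$-spin
model.

We present two results. The first proves that such a separation occurs next to a
dynamic GGT, including that of the $3+16$ model. The second computes all the
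time-scales when the interaction orders are large, and decides when RSB steps do
correspond to time-scales.

We begin with the model. Configurations lie on the sphere $|\sigma|^2=N$, with
uniform probability $d\sigma$ and overlap $R(\sigma,\sigma')=\sigma\cdot\sigma'/N$.
The Gibbs measure is $\nu(d\sigma)=e^{H(\sigma)}d\sigma/Z$, where
$H=-\beta\mathcal H$ is a centered Gaussian field with covariance $Ng(R)$. The
mixture $g$ is a polynomial with nonnegative coefficients and only terms of degree
at least three.\footnote{For the $s+p$ model,
$g(q)=\beta^2(J_s^2q^s+J_p^2q^p)/2$. As usual, we include the couplings with
repeated indices, which make the model exactly isotropic.} The Langevin process
$X_t$ has generator $\Delta+\nabla H\cdot\nabla$ on the sphere and starts from
$\nu$. Its semigroup is $P_t$, with symmetric density $p_t(x,y)$ relative to
$\nu$. We study
\begin{equation}
C_N(t)=\E\,R(X_0,X_t),\qquad V(q)=-\tfrac12\bigl[g(q)+q+\ln(1-q)\bigr],
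\end{equation}
where $\E$ includes the disorder average and $V$ is the replica symmetric
potential \cite{FP}. The zeros of $V'$ solve the Mode Coupling condition
$g'(q)=q/(1-q)$. We call the largest one $q_+(g)$.

A mixture $g_c$ with at least two terms is a \emph{dynamic GGT point} if $V>0$ on
$(0,1)$, and $V'$ has a simple zero $q_1^c>0$, has a double zero $q_2^c>q_1^c$, and
is positive elsewhere on $(q_1^c,1)$. Let $g$ have the same degrees as $g_c$, and
let $\eta$ be the largest difference between their coefficients. We say that $g$ is
\emph{below} the transition if its $V'$ takes negative values near $q_2^c$. This
happens, for instance, when the temperature is lowered. Let $q_1$ be the zero of
$V'$ near $q_1^c$, and let $q_2=q_+(g)$.

\medskip\noindent
\emph{First result. For every dynamic GGT point there are $K,\theta_*>0$ with the
following property. For every $g$ below the transition with $\eta$ small enough,
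there is $\theta_g>0$ such that}
\begin{equation}\label{one}
\lim_{N\to\infty}C_N(t_N)=
\begin{cases}
q_2 & \text{if }\ t_N\to\infty,\ \ t_N\le e^{\theta_gN},\\
q_1 & \text{if }\ e^{K\sqrt\eta\,N}\le t_N\le e^{\theta_*N},\\
0   & \text{if }\ t_N\ge e^{KN}.
\end{cases}
\end{equation}
Since $K$ and $\theta_*$ do not depend on $\eta$, the ratio
$\tau_\alpha/\tau_{\rm JG}$ is exponentially large in $N$.

The $3+16$ model has such a point. Take $g_c'=\mu_3q^2+\mu_{16}q^{15}$ with
\[
\mu_3=\tfrac{500}{117},\qquad
\mu_{16}=\tfrac{80}{13}\bigl(\tfrac{10}9\bigr)^{14}\simeq26.90,
\]
that is, $T/J_3\simeq0.592$ and $J_{16}/J_3\simeq1.086$. Then
$\psi(q)=2V'(q)/q=(1-q)^{-1}-\mu_3q-\mu_{16}q^{14}$ satisfies
$\psi(0.9)=\psi'(0.9)=0$ exactly. Moreover $\psi(0)=1$, $\psi(0.64)\simeq-0.009$
and $\psi(0.65)\simeq0.015$. By Descartes' rule $(1-q)\psi$ has at most four
positive zeros. They are therefore a simple zero in $(0,0.64)$, a simple zero
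$q_1^c\in(0.64,0.65)$ and the double zero $q_2^c=0.9$. Finally,
$2V(0.64)\simeq0.0069$ and $2V'\ge-0.05$ on $[0.64,0.65]$. Thus $V$ is positive at
its only interior minimum, $q_1^c$, and hence on $(0,1)$.

The proof of Eq.~\eqref{one} uses three known facts. The letter $K$ denotes
constants independent of $N$.

(i) With probability tending to one, $H$, its gradient and its Hessian are bounded
by $KN$, $K\sqrt N$ and $K$ on the ball of radius $2\sqrt N$. Bakry-\'Emery theory
\cite{BGL} then shows that $P_t$ multiplies Lipschitz constants by at most
$e^{Kt}$, and that $P_t(x,\cdot)$ has Poincar\'e constant at most $2te^{2Kt}$. The
log-Harnack inequality gives $I(1)\le KN$ for
$I(t)=\iint p_t\ln p_t\,d\nu\,d\nu\ge0$. Hence
\begin{equation}\label{fisher}
\int_1^\infty\!\mathcal J(t)\,dt\le KN,\qquad
\mathcal J(t)=-I'(t)=\iint|\nabla_x\ln p_t|^2\,p_t\,d\nu\,d\nu .
\end{equation}
For a vector valued $G$ put $\D(G)=\int|\nabla G|^2d\nu$. At fixed disorder, the
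spectral theorem gives
\begin{equation}\label{spec}
\E|G(X_t)-G(X_0)|^2\le2t\,\D(G),\qquad
\D(P_{t/2}G)\le t^{-1}\textstyle\int|G|^2d\nu .
\end{equation}
With $\hat x=x/\sqrt N$ we have $C_N(t)=\E\int|P_{t/2}\hat x|^2d\nu$, which is
nonincreasing in $t$.

(ii) Consider a spherical model with mixture $\xi$, a linear term being allowed. By
the Crisanti-Sommers formula and its optimality criterion \cite{Ta}, for every
$u_0\in[0,1)$,
\begin{equation}\label{CS}
\lim N^{-1}\E\ln Z\le\tfrac12\Bigl[\xi(1)-\xi(u_0)+\frac{u_0}{1-u_0}+\ln(1-u_0)\Bigr].
\end{equation}
Equality holds if $u_0$ maximizes
$\Xi(u)=\xi(u)-\int_0^u\!\int_0^w[1-\max(z,u_0)]^{-2}dz\,dw$.

(iii) If $V>0$ on $(0,1)$ and $t$ is fixed, then $R(X_0,X_t)\to c(t)$ in
probability \cite{DS}, where $c(0)=1$ and
$\dot c(t)+c(t)+\int_0^tg'(c(t-u))\dot c(u)\,du=0$.\footnote{Ref.~\cite{DS} treats a
soft spherical constraint, stiffened after $N\to\infty$. In that limit the squared
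radius divided by $N$ tends to one, uniformly on bounded times. By It\^o's formula
the confining force drops out of the equation for the radial projection, which is
the spherical equation up to relative errors $o(1)$. Gronwall's lemma and (i) then
transfer the result to $X_t$; cf.~Ref.~\cite{Se}.} The function $c$ decreases to
$q_+(g)$ \cite{GS}.

We work in the \emph{planted} ensemble, in which $X$ is uniform and
$H=W+Ng(R(X,\cdot))$, with $W$ an independent copy of the original field. Given
$H$, the law of $X$ is exactly $\nu$. Let $Z(I)$ be the part of $Z$ with
$R(X,\sigma)\in I$. On the section $R(X,\sigma)=q$, the field $W$ is, up to a
constant of order $\sqrt N$, a spherical model with
$\xi(u)=g(q^2+(1-q^2)u)-g(q^2)$. Apply Eq.~\eqref{CS} with $u_0=|q|/(1+|q|)$, and
add the planted energy $g(q)$ and the entropy $\frac12\ln(1-q^2)$. The free energy
$f(q)$ of the section then satisfies
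\begin{equation}\label{band}
f(q)\le g(1)/2-V(|q|).
\end{equation}
By (i) and Gaussian concentration, $N^{-1}\ln Z(I)\to\sup_If$ for intervals $I$.

Equality holds in Eq.~\eqref{band} if $q>0$ is a local minimum of $V$ and
$V\ge V(q)$ on $[q,1)$. Indeed, put $z=q^2+(1-q^2)u$. For $z\ge q$ one finds
$\Xi'(u)/(1-q^2)=-2V'(z)$. For $z\le q$ the same quantity is
$g'(z)-(z-q^2)/(1-q)^2$. This is nonnegative because $g'$ is convex,
$g'(q)=q/(1-q)$ and $g''(q)\le(1-q)^{-2}$.

The planted law of $H$ has density $\mathcal L=Ze^{-Ng(1)/2}$ with respect to the
original one. Fix a small $\delta>0$. If $V>0$, the part $\mathcal L_1$ of
$\mathcal L$ with $|R|>\delta$ tends to zero in probability, by Eq.~\eqref{band}.
The rest has mean $\int_{|R|\le\delta}e^{Ng(R)}d\sigma\to1$, because $g=O(q^3)$.
Since $\E\mathcal L^{-1}=1$, we get
$\E[\mathcal L+\mathcal L^{-1}-2;\,\mathcal L_1\le\epsilon]\le\epsilon+o(1)$ for all
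$\epsilon>0$. Thus $\mathcal L\to1$, and the two laws of $H$ are at vanishing total
variation distance. We also see that two Gibbs samples have vanishing overlap. The
spectral gap is at least $e^{-KN}$, by comparison with the uniform measure, so the
last line of Eq.~\eqref{one} follows.

We next show that \emph{the plateaus last exponentially long}. Let $q$ be $q_1$ or
$q_2$. Choose $0<r'<r<q$ and $\Delta_0>0$ such that $q$ is the only minimizer of $V$
on $[r,1)$, and $V\ge V(q)+\Delta_0$ on $[r',r]$. For $q=q_1$ these choices can be
made independently of $\eta$. Let $G(x)$ be the mean of $\hat\sigma$ under
\[
\pi_x(d\sigma)\propto\exp\{-N^2(r-R(x,\sigma))_+\}\,\nu(d\sigma).
\]
Differentiation gives $|\nabla G(x)|\le2N^{3/2}\pi_x(R<r)$. By Eq.~\eqref{band}, its
equality case and Gaussian concentration, $\pi_X(R<r)\le e^{-N\Delta_0/2}$ outside
an exponentially rare event. Therefore $\E\D(G)\le e^{-2\theta N}$ for large $N$,
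where $\theta>0$ depends only on $\Delta_0$ and on an upper bound for $g(1)$. Also
$\E\,\hat X\cdot G(X)\to q$.

To compute $\E|G(X)|^2$, consider the part of $W$ that is linear in the component of
$\sigma$ orthogonal to $X$. Its covariance is $Ng'(RR')(R_{12}-RR')$, where $R,R'$
are the overlaps of two replicas with $X$ and $R_{12}$ is their mutual overlap.
Multiply this part by $\sqrt\lambda$. By Eq.~\eqref{CS}, the limit of
$N^{-1}\E\ln Z([r,1])$ is at most
\[
\max_{z\ge r}\bigl[g(1)/2-V(z)+\tfrac12(\lambda-1)g'(z^2)(1-z)\bigr],
\]
with equality at $\lambda=1$. This bound is differentiable there, and the free
energy is convex in $\sqrt\lambda$. Its $\lambda$-derivative at $1$ thus tends to
$\frac12g'(q^2)(1-q)$. By Gaussian integration by parts, the same derivative is
$\frac12g'(q^2)(1-\E R_{12})+o(1)$. Hence $\E|G(X)|^2=\E R_{12}+o(1)\to q$. For
$t\le e^{\theta N}$, Eq.~\eqref{spec} and the symmetry of $P_t$ now give
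\[
q+o(1)=\E\,\hat X\cdot P_{t/2}G(X)\le\sqrt{C_N(t)}\,\sqrt{q+o(1)} .
\]
So $\liminf C_N(t)\ge q$. Together with (iii) and monotonicity, this proves the
first line of Eq.~\eqref{one} and the lower bound in the second.

It remains to show that \emph{the correlation has fallen to $q_1$ by time
$e^{K\sqrt\eta N}$}. The idea is to erase a small part of the disorder. This melts
the inner states, and the resulting motion is cheap for the true dynamics. One must
then check that restoring the erased part does not reveal the initial state.

Pick two degrees $s<p$ present in $g_c$, and put $\varphi(\rho)=\rho^{p/s}$ and
$\rho_i^c=(q_i^c)^s$. By strict convexity we can fix $\kappa',\kappa$ with
\begin{equation}\label{kappa}
\varphi'(\rho_1^c)<\frac{\varphi(\rho_2^c)-\varphi(\rho_1^c)}{\rho_2^c-\rho_1^c}
<\kappa'<\kappa<\varphi'(\rho_2^c).
\end{equation}
Let $d=M\eta$, with $M$ a large constant, and define
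\[
g_{v,u}(q)=g(q)+(v-d)q^p+uq^s,\qquad 0\le v\le2d,\quad0\le u\le2\kappa d .
\]
For small $\eta$ these are all mixtures with $V>0$, and $g_{d,0}=g$. We realize them
on one probability space. Let $H_0$ be planted at $X$ with mixture $g_{0,0}$. Put
$\Phi_r(x)=\hat x^{\otimes r}$ and $y_r(v)=v\sqrt N\Phi_r(X)+w_r(v)$, where the $w_r$
are independent standard Brownian tensors. Then
\[
H_{v,u}=H_0+\sqrt N\,y_p(v)\cdot\Phi_p+\sqrt N\,y_s(u)\cdot\Phi_s
\]
is planted with mixture $g_{v,u}$. Its Gibbs measure is the law of $X$ given
$H_0,y_p(v),y_s(u)$.

Run the dynamics of $H_0$ from $X$ for a time $t_0$, and call the end point $Y$. By
Eq.~\eqref{fisher} we can choose a deterministic $t_0\in[\ln\ln N,2\ln\ln N]$ for
which $\mathcal J(t_0)$ has mean $o(N)$ on the event in (i). Let $\pi_{v,u}$ be the
law of $X$ given $H_0,y_p(v),y_s(u)$ \emph{and} $Y$. Let $R_{v,u}$ be the overlap of
two independent samples from it. The moment $\E R_{v,u}^r=\E|\pi_{v,u}(\Phi_r)|^2$ is
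nondecreasing in $v$ and $u$, by Jensen's inequality. We will prove that
\begin{equation}\label{goal}
\limsup\E R_{d,0}\le q_1 .
\end{equation}

This suffices. Take $H=H_{d,0}$ and $G=P_{t/2}\hat x$. With probability tending to
one, $H-H_0$ oscillates by at most $K\sqrt d\,N$. Changing measure from $H$ to $H_0$
and back in Eq.~\eqref{spec} gives
\[
\E|G(Y)-G(X)|^2\le2t_0\,e^{K\sqrt d\,N}/t+o(1).
\]
This vanishes for $t\ge e^{K\sqrt\eta N}$, after enlarging $K$. Conditioning on
$H_0,y_p(d),Y$, we then find
\[
C_N(t)\le C_N(t/2)=\E\,\hat X\cdot G(Y)+o(1)\le\sqrt{\E R_{d,0}}\,\sqrt{C_N(t)}+o(1),
\]
so that $\limsup C_N(t)\le q_1$.

The first step towards Eq.~\eqref{goal} is the weaker bound
\begin{equation}\label{loc}
|R_{v,u}|\le q_+(g_{v,u})+o(1)\quad\text{in probability}.
\end{equation}
It holds because $\pi=\pi_{v,u}$ is locally stationary, in the sense of
Ref.~\cite{Li}. The density of $\pi$ relative to the Gibbs measure of $H_{v,u}$ is
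proportional to the kernel $p_{t_0}(\cdot,Y)$ of $H_0$. Its Fisher information
$\mathcal J_\pi$ therefore has the same mean as $\mathcal J(t_0)$. For even $r$, the
function $\phi=\pi(\Phi_r)\cdot\Phi_r$ is $r/\sqrt N$-Lipschitz. Let $P'$ be the
semigroup of $H_{v,u}$. For fixed $\tau$, integration by parts and (i) give
\[
|\pi(\phi)-\pi(P'_\tau\phi)|\le r\tau e^{K\tau}\sqrt{\mathcal J_\pi/N}\to0 .
\]
By (iii), $\E|P'_\tau\Phi_r(X)|^2\to c(2\tau)^r$. The Cauchy-Schwarz inequality then
gives $\E R_{v,u}^r\le[\E R_{v,u}^r\;c(2\tau)^r]^{1/2}+o(1)$. Letting
$\tau\to\infty$ and then $r\to\infty$ proves Eq.~\eqref{loc}.

The second step compares different values of $(v,u)$ by convexity, as in the
Hamilton-Jacobi approach to inference \cite{CMX}. Suppose Eq.~\eqref{goal} fails. By
Markov's inequality and a diagonal argument we can fix values of $(H_0,Y)$, along a
subsequence, with three properties: $H_0$ obeys (i); Eq.~\eqref{loc} holds
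conditionally whenever $v/d$ and $u/d$ are rational; and the conditional mean of
$R_{d,0}$ has a limit larger than $q_1$. From now on averages are conditional on
these values. By reversibility $X$ has law $\omega=P_{t_0}(Y,\cdot)$, for the
dynamics of $H_0$. Its Poincar\'e constant is $o(N)$. Define
\[
F_N(v,u)=N^{-1}\E\ln\mathcal Z,\qquad
\mathcal Z=\int e^{H_{v,u}-H_0-N(v+u)/2}\,d\omega .
\]
Let $M_r$ and $\Gamma_{rr'}$ be the means and covariances of $\Phi_p,\Phi_s$ under
$\pi_{v,u}$. Write $\partial_p=\partial_v$ and $\partial_s=\partial_u$. Gaussian
integration by parts and Bayes' rule give
\[
\partial_rF_N=\tfrac12\E|M_r|^2=\tfrac12\E R^r,\qquad
\partial_r\partial_{r'}F_N=\tfrac N2\E\|\Gamma_{rr'}\|_{\rm HS}^2 .
\]
The Hessian is positive semidefinite by the Schur product theorem. A subsequence of
$F_N$ thus converges uniformly to a convex function $F$.

For $r=s,p$, the variance of $R^r$, integrated over $(v,u)$, tends to zero. Its
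thermal part is at most $3\E\|\Gamma_{rr}\|_{\rm HS}$, whose integral vanishes by the
formula for $\partial_r^2F_N$. For the remaining part, note that $\ln\mathcal Z$ is
$K\sqrt N$-Lipschitz in $X$ and in the noise, so its variance is $o(N^2)$. By It\^o's
formula, its increment over a parameter interval of length $\delta$ is
$\frac N2\int|M_r|^2$, plus a martingale of variance at most $N\delta$. Hence the
average of $|M_r|^2$ over that interval concentrates. As $M_r$ is a bounded
martingale, this average differs from the initial value by $O(\sqrt\delta)$ in
integrated mean. We then let $\delta\to0$.

Along a further subsequence, at almost every point, $|R|$ therefore converges to a
constant $\rho^{1/s}$, and
\begin{equation}\label{HJ}
2\nabla F=(\varphi(\rho),\rho).
\end{equation}
Approach $(d,0)$ through such points with $v>d$ and $u>0$. We obtain a subgradient
$\frac12(\varphi(\rho),\rho)$ of $F$ at $(d,0)$, with
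\[
\rho_1:=q_1^s<\rho\le q_2^s .
\]
The lower bound comes from our assumption and the monotonicity of the moments. The
upper bound comes from Eq.~\eqref{loc} and the upper semicontinuity of $q_+$.

Put $u_1=d\varphi'(\rho_1)$ and $w_*=\kappa d-u_1$. For $0\le w\le w_*$ we claim that
\begin{align}
2F(0,u_1+w)&\ge2F(d,0)-d\varphi(\rho)+(u_1+w)\rho,\label{a}\\
2F(d,0)&\ge2F(0,u_1)+d\varphi(\rho_1)-u_1\rho_1,\label{b}\\
2F(0,u_1+w)&\le2F(0,u_1)+\rho_1w+Kw^2,\label{c}
\end{align}
with $K$ independent of $\eta$. The first line is the subgradient inequality. The
second follows by integrating Eq.~\eqref{HJ} along the segment from $(0,u_1)$ to
$(d,0)$, or nearby parallel ones, since $\varphi$ lies above its tangent at $\rho_1$.
For the third, note that the mixture $g_{0,u}$ has
\[
2V'(q)=2V'_{g_c}(q)+O(\eta)+sq^{s-1}\bigl[d\varphi'(q^s)-u\bigr].
\]
For $u\le\kappa d$ and $M$ large, Eq.~\eqref{kappa} makes this positive in a fixed
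neighborhood of $q_2^c$. So $q_+(g_{0,u})$ is the simple zero near $q_1^c$. This zero
is Lipschitz in $u$, and it equals $q_1$ at $u=u_1$. Integrating Eq.~\eqref{loc} gives
Eq.~\eqref{c}.

Set $x=\rho-\rho_1>0$. The three inequalities combine into
\[
wx-Kw^2\le d\bigl[\varphi(\rho)-\varphi(\rho_1)-\varphi'(\rho_1)x\bigr],
\qquad0\le w\le w_* .
\]
By Eq.~\eqref{kappa} the bracket is at most $(\kappa'-\varphi'(\rho_1))x$. The choice
$w=w_*$ thus gives $(\kappa-\kappa')dx\le Kw_*^2$, that is, $x=O(d)$. Since $w_*$ is
of order $d$, we may next take $w=\zeta x$, with a small constant $\zeta>0$
independent of $\eta$. The bracket is $O(x^2)$, so $\zeta x^2/2\le O(d)\,x^2$. This is
false for small $\eta$. Eq.~\eqref{goal} follows, and the first result is proved.

\medskip
We now turn to large interaction orders, where the barriers can be computed and the
thermodynamic glass phases can be reached. Fix $k$, numbers $b_j>0$ and
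$0=A_0<A_1<\dots<A_k$. For a large parameter $L$, let
\begin{equation}
g(q)=L\sum_{j=1}^kb_jq^{p_j},\qquad \frac{\ln p_j}{2L}\to A_j\quad(L\to\infty).
\end{equation}
The limit $N\to\infty$ is always taken first, at fixed $L$ and $p_j$. Let
$e_1,\dots,e_k$ be the unique maximizer of the GREM variational problem \cite{CCP}
\begin{equation}\label{grem}
F=\max\Bigl\{\sum_j(e_j-c_j)\,:\ c_1+\dots+c_l\le A_l\ \text{ for all }l\Bigr\},
\qquad c_j=\frac{e_j^2}{2b_j}.
\end{equation}
The Lagrange conditions give $m_j:=e_j/b_j\in(0,1]$. We define configurational
entropies, barriers and relaxation exponents by
\begin{equation}\label{bar}
S_j=\min_{l\ge j}\Bigl(A_l-\sum_{i\le l}c_i\Bigr),\qquad
B_j=F+A_j-S_j-\sum_{i<j}e_i,\qquad\theta_j=\max_{i\ge j}B_i ,
\end{equation}
with $S_0=0$, $\theta_0=\infty$ and $\theta_{k+1}=0$. Below, $\dist$ is the angular
distance.

\medskip\noindent
\emph{Second result. There is $K=K(A,b)$ such that the following holds for small
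$\epsilon>0$ and $L\ge L_0(\epsilon)$. There is a random set $\G$, with
$\nu(\G)\to1$ in probability, on which $\dist(x,y)<\epsilon/\sqrt{p_j}$ is an
equivalence relation for each $j$. Call its classes $\mathcal C_j(x)$ the level-$j$
clusters, and put $\mathcal C_0(x)=\G$. For $j=0,\dots,k$,}
\begin{equation}\label{two}
\int_\G\bigl\|P_t(x,\cdot)-\nu(\,\cdot\,|\mathcal C_j(x))\bigr\|_{\rm TV}\,\nu(dx)\to0
\quad\text{if}\quad
\theta_{j+1}+K\epsilon\le\frac{\ln t}{LN}\le\theta_j-K\epsilon ,
\end{equation}
\emph{in probability as $N\to\infty$. If $p_1$ is odd, two Gibbs samples lie in the
same level-$j$ cluster, $j\ge1$, with averaged probability $1-m_j+O(\epsilon)$.}

\medskip
In the $j$-th time window the system is thus fully equilibrated inside its
level-$j$ cluster, and has not left it.

For the proof, write $H=LN\sum_jh_j$, where the $h_j$ are independent with
covariance $b_jR^{p_j}/(LN)$. Put
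\[
\delta=\epsilon^3,\qquad\ell_j=\epsilon/\sqrt{p_j},\qquad\ell_j^+=L/\sqrt{p_j},
\]
with $\ell_0=\ell_0^+=\pi$ and $\ell_{k+1}=\ell_{k+1}^+=0$. The ball $D(x,r)$ has
volume $v(r)=r^{N-1}e^{O(N)}$. We abbreviate $\ex a=\exp\{LN(a+O(\epsilon))\}$, so
that $v(\ell_j)$ and $v(\ell_j^+)$ are both $\ex{-A_j}$. Constants, including a small
$\gamma>0$, now depend only on $A$ and $b$. The symbol $o_L$ denotes a quantity that
vanishes as $N\to\infty$ and then $L\to\infty$. Statements on the landscape hold with
probability tending to one.

We first describe \emph{the landscape}. Uniformly on the sphere,
\begin{equation}\label{lip}
|h_j(x)-h_j(y)|\le K\sqrt{p_j}\,\dist(x,y).
\end{equation}
Indeed, $\sup|h_j|$ is the operator norm of the symmetric tensor defining $h_j$. A
union bound on a net of mesh $1/(2p_j)$ shows that it is at most $K$, because
$\ln p_j=O(L)$. The derivative of $h_j$ per unit angle has variance $b_jp_j/(LN)$, and
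is $Kp_j^2$-Lipschitz in position and direction. A second union bound, with mesh
$p_j^{-2}$, gives Eq.~\eqref{lip}.

Let $\T=\{x:|h_j(x)-e_j|\le\delta\text{ for all }j\}$, and condition on values
$h_j(x)$ with $x\in\T$. The points $y$ whose distance from $\{x,-x\}$ lies between
$\ell_{l+1}^+$ and $\ell_l^+$ have volume at most $e^{-LN(A_l-o_L)}$. For $i>l$, the
correlation of $h_i(y)$ with $h_i(x)$ is at most $e^{-L^2/2}$ in modulus. Such a
point thus belongs to $\T$ with probability at most
$\exp\{-LN(\sum_{i>l}c_i-O(\delta))\}$. Summing over $l\ge j$, we get for
$0\le j\le k$
\begin{equation}\label{pair}
\E\bigl[\mathrm{vol}(\T\cap D(x,\ell_j^+))\,\big|\,h(x)\bigr]
\le\exp\Bigl\{-LN\Bigl(\sum_ic_i+S_j-O(\delta)\Bigr)\Bigr\}.
\end{equation}

For $j=0$ this is a second moment bound. By the Paley-Zygmund inequality,
$\ln Z\ge LN(F-O(\delta))$ with probability at least $e^{-O(\delta)LN}$. Gaussian
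concentration upgrades this to $\ln Z\ge LN(F-O(\sqrt\delta))$ with probability
tending to one. The width of the window is arbitrary in this argument, so
$\ln Z\ge LN(F-o_L)$.

Conversely, Eq.~\eqref{lip} and a union bound with mesh $1/(L\sqrt{p_l})$ give
$\sum_{i\le l}h_i^2/(2b_i)\le A_l+o_L$ everywhere. Under these constraints, a first
moment bound and the strict concavity in Eq.~\eqref{grem} give
\[
\ln Z=LN(F+o_L),\qquad\nu(\T)\to1 .
\]
The first moment also gives a transfer rule. If a property of $x\in\T$ fails with
conditional probability at most $e^{-\gamma\epsilon^2LN}$, then it fails on a set of
vanishing Gibbs weight. This is because $\delta\ll\epsilon^2$.

Let $\G$ be the set of $x\in\T$ with the three properties below. The transfer rule
applies to each.
\begin{enumerate}
\item[(a)] For $j\ge1$, no point of $\T$ is at a distance from $x$ in
$[\ell_j,\ell_j^+]$. If $p_1$ is odd, none is within $\ell_1^+$ of $-x$. At such a
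point, $h_j$ (respectively $h_1$) has correlation $z\le1-\epsilon^2/4$ with its value
at $x$. It must exceed its conditional mean by $(1-z)e_j/2$, while its conditional
variance is at most $2b_j(1-z)/(LN)$. A net of mesh $\delta/\sqrt{p_j}$ in this region
has only $e^{o_LLN}$ points.
\item[(b)] For $j\ge1$, $\nu(\T\cap D(x,\ell_j))\le\ex{-S_j}$. This follows from
Markov's inequality applied to the volume in Eq.~\eqref{pair}.
\item[(c)] For $j\ge0$ and all $u\in D(x,2\ell_j)$ outside a set of volume
$o(v(\ell_j))$, every $h_i$ is at least $-\epsilon$ on the geodesic from $x$ to $u$.
To see this, discard the $u$ with $R(x,u)<-1/2$. On the remaining geodesics the
conditional mean $R^{p_i}h_i(x)$ is at least $-\epsilon/4$. By Eq.~\eqref{lip}, only
an $N$-independent number of points need be checked. Each geodesic therefore fails
with probability at most $e^{-2\gamma\epsilon^2LN}$, and Markov's inequality applies.
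\end{enumerate}

Property (a) gives the equivalence relations, and the clusters are nested. Moreover,
\begin{equation}\label{count}
\nu(\mathcal C_j(x))\le\ex{-S_j},\qquad
\#\{\text{level-$j$ clusters}\}\le\ex{S_j}.
\end{equation}
The first bound is (b). For the second, fix $l\ge j$ and draw a ball of radius
$\ell_l$ around one point of each level-$l$ cluster. These balls are disjoint. They
lie in the set where $h_i=e_i+O(\epsilon)$ for $i\le l$, whose volume is at most
$\ex{-\sum_{i\le l}c_i}$ by Markov's inequality. Now minimize over $l$.

Gaussian integration by parts gives $\E\,\nu(h_j)=b_j(1-\E R^{p_j})$, where $R$ is the
overlap of two Gibbs samples. For odd $p_1$, property (a) shows that on
$\G\times\G$ the function $R^{p_j}$ is within $\epsilon$ of the indicator of a common
level-$j$ cluster. This proves the last assertion of the second result.

We next show that \emph{a level-$j$ cluster is not left before time
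$\ex{\theta_j}$}. The reason is that any exit path must give up the energy of all
the inner levels at the same time.

There is $n=n(\epsilon)$ such that, inside any ball of radius $\ell_i^+$, the set
$\{h_i>\epsilon\}$ is covered by $n$ balls of radius $\sqrt{L/p_i}$. Otherwise a net of
mesh $\delta/\sqrt{p_i}$ would contain $n$ points with $h_i>\epsilon/2$, at mutual
distances between $\frac12\sqrt{L/p_i}$ and $3\ell_i^+$. There are at most
$e^{LN(A_i+o_L)}$ such tuples. Their correlations are $o_L$, so each has probability
at most $e^{-LNn\epsilon^2/(16b_i)}$. A large $n$ excludes them all.

Consider a path whose ends are at least $\ell_i^+/2$ apart. For large $L$, the
covering balls miss some annulus of width $1/\sqrt{p_i}$, centered at its starting
point and of radius below $\ell_i^+/2$. The path thus has a piece on which
$h_i\le\epsilon$, with ends at least $1/\sqrt{p_i}\ge\ell_{i+1}^+/2$ apart. Iterate
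this for $i=j,\dots,k$. Every path from $D(z,\ell_j)$ to the complement of
$D(z,\ell_j^+)$ then spends a length at least $1/\sqrt{p_k}$ in
\[
U_j=\{h_i\le\epsilon\text{ for all }i\ge j\}.
\]

Choose a point $z$ in a level-$j$ cluster $\mathcal C$. Let $\lambda(x)$ be the
infimum of the length spent in $U_j$ by paths from $D(z,\ell_j)$ to $x$, and put
$\phi_{\mathcal C}=\min(1,\sqrt{p_k}\,\lambda)$. This function is $0$ on $\mathcal C$
and, by (a), $1$ on the rest of $\G$. Its gradient is bounded, and is supported in
$U_j\cap D(z,\ell_j^+)$. There Eq.~\eqref{lip} gives $h_i\le e_i+O(\epsilon)$ for
$i<j$. By Eq.~\eqref{count},
\[
\sum_{\mathcal C}\D(\phi_{\mathcal C})\le\ex{S_j-A_j+\textstyle\sum_{i<j}e_i-F}=\ex{-B_j}.
\]
By Eq.~\eqref{spec}, $X_0$ and $X_t$ lie in the same level-$j$ cluster with
probability at least $1-2t\ex{-B_j}-o(1)$. Since the clusters are nested, $B_j$ can be
replaced by $\theta_j$.

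Finally, \emph{a level-$j$ cluster is equilibrated by time $\ex{\theta_{j+1}}$}. We
use paths that avoid low Boltzmann weights, as was done for the Random Energy Model in
Ref.~\cite{FIKP}. Draw $x$ from $\nu$ restricted to $\G$, and $u$ uniformly from
$D(z,\ell_j)$, where $z$ is the chosen point of $\mathcal C_j(x)$. Discard the pairs
excluded in (c), whose weight is $o(1)$. Let $w$ be the point at a fraction $a$ of the
geodesic from $x$ to $u$.

The map $u\mapsto w$ has Jacobian at least $a^{N-1}$, because
$\sin a\vartheta\ge a\sin\vartheta$ on $[0,\pi]$. With $r=2a\ell_j$, the density of $w$
relative to the volume is therefore at most
\begin{equation}\label{dens}
e^{O(N)}\,\nu(\G\cap D(w,r))/v(r).
\end{equation}
Choose $i\ge j+1$ with $2\ell_i<r\le2\ell_{i-1}$. By Eq.~\eqref{lip} and (c), the Gibbs
density at $w$ is at least $\ex{\sum_{l<i}e_l-F}$. If $i\le k$, at most
$v(2r)/v(\ell_i)$ level-$i$ clusters meet $D(w,r)$. By Eq.~\eqref{count}, the
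expression \eqref{dens} is then at most $\ex{A_i-S_i}$, and the ratio of the two
densities is at most $\ex{B_i}$. If $i=k+1$, the ratio is at most $\ex0$, because
$\G\subset\T$.

Let $\Psi$ be smooth and Hilbert space valued, with $|\Psi|\le1$. Integrating its
gradient along the geodesics, we obtain
\[
\sum_{\mathcal C}\nu(\mathcal C)\,\mathrm{Var}_{\nu(\cdot|\mathcal C)}\Psi
\le\ex{\theta_{j+1}}\,\D(\Psi)+o(1).
\]
Take $\Psi(x)=\sqrt{p_{t'}(x,\cdot)}\in L^2(\nu)$, for which
$\D(\Psi)=\mathcal J(t')/4$. By Eq.~\eqref{fisher} there is $t'\in[1,t]$ with
$\mathcal J(t')=O(N/t)$, at fixed $L$. In the time window of Eq.~\eqref{two}, two
typical points of one cluster thus have transition laws at vanishing Hellinger
distance at time $t'$. The same holds in total variation at the later time $t$. Hence
$P_t(x,\cdot)$ is close to $\nu(\cdot|\mathcal C)P_t$. This last measure is at most
$\nu/\nu(\mathcal C)$, and we have shown that on average it gives $\mathcal C$ a weight
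$1-o(1)$. It is therefore close to $\nu(\cdot|\mathcal C)$, which proves
Eq.~\eqref{two}.

\medskip
Let us apply this to the $s+p$ model, with $s$ odd and large and $p=s^{1+y+o(1)}$,
$y>0$. We take $L=\frac12\ln s$, so that $A_1=1$, $A_2=1+y$,
$b_1=\beta^2J_s^2/\ln s$ and $b_2=\beta^2J_p^2/\ln s$. In every phase,
Eq.~\eqref{bar} reduces to
\begin{equation}
B_2=e_2,\qquad B_1=e_1+e_2-\min(c_2,y).
\end{equation}
The 2RSB region is $b_1>b_2/y>2$. There $c_1=1$, $c_2=y$ and
$0<m_1<m_2<1$.\footnote{Here 2RSB means that the three cases (different clusters, same
cluster but different states, same state) have positive weights $m_1$, $m_2-m_1$ and
$1-m_2$, up to $O(\epsilon)$. We make no claim on the finer structure of the Parisi
measure at finite $s$.} Table~\ref{tab} gives the exponents $\theta_{\rm JG}=\theta_2$
and $\theta_\alpha=\theta_1$.

\begin{table}[h]
\centering
\caption{Relaxation in the 2RSB region, with $\ln\tau\simeq\theta LN$.}\label{tab}
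\begin{tabular}{|l|c|c|c|}
\hline
REGIME & CONDITION & $\theta_{\rm JG}$ & $\theta_\alpha$\\ \hline
Separated & $\sqrt{2b_1}>y$ & $\sqrt{2yb_2}$ & $\sqrt{2b_1}+\sqrt{2yb_2}-y$\\
Merged & $\sqrt{2b_1}\le y$ & $\sqrt{2yb_2}$ & $\sqrt{2yb_2}$\\ \hline
\end{tabular}
\end{table}

Since $b_1>2$, the merged regime exists if and only if $y>2$, that is, when $p$ grows
as a power of $s$ larger than three. Its boundary is the analogue of the ``fine
tuning'' temperature found by Fontes and Gayrard for random hopping in the GREM
\cite{FG}. In the separated regime, eliminating the temperature gives, to leading
exponential order,
\begin{equation}\label{ngai}
\tau_\alpha=\bigl(t_c^{-n}\tau_{\rm JG}\bigr)^{1/(1-n)},\qquad
n=\frac{J_s}{J_s+\sqrt y\,J_p},\qquad\frac{\ln t_c}{LN}=y^{3/2}\frac{J_p}{J_s}.
\end{equation}
This has the form of Ngai's relation, with $n$ and $t_c$ independent of
temperature.\footnote{In the Coupling Model $1-n$ is also a stretching exponent. No
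such identification is made here.}

For general $k$, let the ratios $b_j/(A_j-A_{j-1})$ decrease strictly and exceed $2$.
Then $c_j=A_j-A_{j-1}$, $0<m_1<\dots<m_k<1$ and $B_j-B_{j+1}=e_j-c_{j+1}$. These
differences are all positive at low temperature, so any number of distinct activated
relaxations can occur.

In conclusion, for the picture proposed in Ref.~\cite{Le} we have shown that
\begin{enumerate}
\item an activated secondary relaxation, from $q_2$ to $q_1$, exists below every
dynamic GGT point, including one of the $3+16$ model, although the thermodynamics
there is still paramagnetic;
\item for large orders, the JG process is equilibration inside a cluster and the
$\alpha$ process is equilibration among clusters, with the barriers of
Eq.~\eqref{bar};
\item the inner level contributes to the $\alpha$ barrier, which yields
Eq.~\eqref{ngai}, but two RSB steps need not give two barriers that differ at leading
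order.
\end{enumerate}
At fixed small orders, such as $3+16$, the exact barriers and the dynamics inside the
static 2RSB phase remain open.

\end{document}
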